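\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{Mtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Ann}{\mathbb A}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cV}{\mathcal V}
\newcommand{\fp}{\mathfrak p}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\diag}{\operatorname{diag}}
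\newcommand{\esssup}{\operatorname*{ess\,sup}}

\begin{document}

\title[Characterization of Dirichlet-to-Neumann maps]
{CHARACTERIZATION OF DIRICHLET-TO-NEUMANN MAPS FOR BOUNDED
CONDUCTIVITIES IN THE PLANE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:} We give a necessary and sufficient condition for an
operator to be the Dirichlet-to-Neumann map of a bounded measurable,
uniformly elliptic conductivity in a simply connected plane domain.
The condition is a family of inequalities for boundary integrals.
As applications we describe the maps that come from isotropic
conductivities and reconstruct the conductivity by linear programming.

\section{INTRODUCTION}

Let $\Om\subset\R^2=\C$ be a bounded simply connected Lipschitz
domain. The electric potential in $\Om$ satisfies
\begin{equation}\label{cond}
\nabla\cdot\sigma\nabla u=0 .
\end{equation}
We write $\Sigma(\Om)$ for the class of measurable, real symmetric
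matrix functions $\sigma$ with $C^{-1}I\le\sigma\le CI$ for some $C$.
The Dirichlet-to-Neumann map
$\Lambda_\sigma:H^{1/2}(\p\Om)\to H^{-1/2}(\p\Om)$ is given by
\[
\langle\Lambda_\sigma(u|_{\p\Om}),\phi|_{\p\Om}\rangle
=\int_\Om\sigma\nabla u\cdot\nabla\phi ,\qquad \phi\in H^1(\Om),
\]
where $u\in H^1(\Om)$ solves \eqref{cond}. A real solution $u$ has a
conjugate function $v$, unique up to a constant, with
\begin{equation}\label{conj}
\nabla v=J\sigma\nabla u\ \text{ in }\Om,\qquad
\p_s v=\Lambda_\sigma u\ \text{ on }\p\Om .
\end{equation}
Here $J$ is the rotation by $\pi/2$ and $\p_s$ is the derivative along
the positively oriented boundary. A quasiconformal change of variables
$F$ turns \eqref{conj} into the same system for
\[
F_*\sigma=\Big(\frac{DF\,\sigma\,DF^t}{\det DF}\Big)\circ F^{-1}.
\]
It preserves the values of $\det\sigma$, and if it fixes the boundary
points it also preserves $\Lambda_\sigma$.

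Calder\'on \cite{Ca} asked whether $\Lambda_\sigma$ determines
$\sigma$. For isotropic conductivities in the plane this was proved by
Nachman \cite{Na} under a smoothness assumption, and by Astala and
P\"aiv\"arinta \cite{AP} in $L^\infty$. Building on work of Sylvester
\cite{Sy1}, Astala, Lassas and P\"aiv\"arinta \cite{ALP} showed that
two conductivities in $\Sigma(\Om)$ have the same map only if they
differ by a quasiconformal change of variables fixing the boundary.
In dimension three a counterexample for bounded isotropic
conductivities has recently been announced \cite{OAI}.

Our subject is existence rather than uniqueness: {\em which operators
are of the form $\Lambda_\sigma$?} In impedance tomography this asks
when a set of measurements is consistent with some conducting body.
The question is known as the characterization problem, and it has long
been listed next to uniqueness, stability and reconstruction; see
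e.g.\ \cite{Uh}.

For finite planar resistor networks the answer is known: the circular
minors of the response matrix must have prescribed signs
\cite{CGV,CIM}. Ingerman and Morrow \cite{IM} proved that the analogous
sign conditions are necessary in the continuum. Existence theorems are
available for layered media, where the problem is one-dimensional
\cite{Sy2,In}. They are also available when $\det\sigma$ is constant,
that is, for Riemann surfaces; see Henkin and Michel \cite{HM},
Sharafutdinov \cite{Sh}, and Belishev and Korikov \cite{BK}. In that
case the solutions come from an algebra of holomorphic functions. For
differentiable conductivities one can pass from boundary data to
scattering data \cite{No,Na}, and the scattering transform is a
bijection of $L^2$ \cite{NRT}. To our knowledge, no necessary and
sufficient condition on the boundary operator has been given for the
class $\Sigma(\Om)$, or for its isotropic members. The purpose of this
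paper is to give one.

For $0<a\le b<\infty$ put
\[
\Sigma_{a,b}(\Om)=\{\sigma\in\Sigma(\Om):\
a\le\sqrt{\det\sigma}\le b\ \text{ a.e.}\}.
\]
These classes exhaust $\Sigma(\Om)$. Let
$\Lambda:H^{1/2}(\p\Om)\to H^{-1/2}(\p\Om)$ be a bounded operator on
real functions with $\langle\Lambda u,1\rangle=0$ for all $u$. Its
{\em Cauchy pairs} form the real vector space
\[
\cV=\{f=u+iv\in H^{1/2}(\p\Om;\C):\ \p_sv=\Lambda u\}.
\]
A list $w\in\cV^n$ of $n$ measurements is thus a loop in $\C^n$.

We write the points of $\C^n$ as $p+iq$ with $p,q\in\R^n$, and consider
the complex structures
\[
J_\gamma(p+iq)=-\gamma^{-1}q+i\gamma p,\qquad a\le\gamma\le b .
\]
A real $2$-form $\omega$ on $\C^n$ is called {\em positive} if
$\omega(\xi,J_\gamma\xi)\ge0$ at every point, for all $\xi\in\C^n$ and
all $\gamma\in[a,b]$. In coordinates, if
\[
\omega=\sum_{j,l}\Big(\tfrac12L_{jl}\,dp_j\wedge dp_l
+M_{jl}\,dp_j\wedge dq_l+\tfrac12N_{jl}\,dq_j\wedge dq_l\Big)
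\]
with $L$ and $N$ antisymmetric, this is the linear matrix inequality
\[
\gamma(M+M^t)+i(L+\gamma^2N)\ge0,\qquad a\le\gamma\le b .
\]
A {\em test form} is a smooth real $1$-form $\alpha$ on $\C^n$ whose
coefficients have bounded gradients. Its integral
$\int_{\p\Om}w^*\alpha$ along a loop of class $H^{1/2}$ is defined by
the duality of $H^{1/2}$ and $H^{-1/2}$.

\begin{Mtheorem}\label{main}
Let $0<a\le b<\infty$, and let
$\Lambda:H^{1/2}(\p\Om)\to H^{-1/2}(\p\Om)$ be a bounded real operator
with $\langle\Lambda u,1\rangle=0$ for all $u$. Then
$\Lambda=\Lambda_\sigma$ for some $\sigma\in\Sigma_{a,b}(\Om)$ if and
only if
\begin{equation}\label{P}
\int_{\p\Om}w^*\alpha\ge0
\end{equation}
for every $n\ge1$, every $w\in\cV^n$, and every test form $\alpha$ on
$\C^n$ such that $d\alpha$ is positive.
\end{Mtheorem}

The proof is in Section \ref{sec:proof}. The admissible forms depend
only on $a$ and $b$, and the simplest ones give familiar facts. The
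forms $p\,dq$ and $\pm(p_1dq_2-p_2dq_1)$ say that $\Lambda$ is
non-negative and symmetric. The case $n=1$ says that the plane curves
$u+iv$ have non-negative winding numbers. Forms with constant $d\alpha$
give bounds such as
\[
\langle\Lambda u_1,u_1\rangle+\langle\Lambda u_2,u_2\rangle
\ge2a\int_{\p\Om}u_1\,du_2 ,
\]
of the kind used in the translation method \cite{KKM}. When $a=b$, the
real parts of holomorphic forms give the moment conditions of Wermer
\cite{We}, which underlie \cite{HM}. We do not know whether a bounded
value of $n$ would suffice when $a<b$.

The idea that we take from \cite{ALP} is the following. Exponentially
growing solutions can be defined {\em outside} $\Om$ from the Cauchy
pairs alone, and their logarithms converge to the isothermal
coordinate of the conductivity. We carry out this construction when no
conductivity is yet known to exist. The interior is replaced by a
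positive current, obtained from \eqref{P} by the Hahn--Banach theorem
as in Sullivan \cite{Su} and Harvey and Lawson \cite{HL}. This current
lives in an infinite-dimensional space, and a priori it could be spread
over a set of any dimension. We show that the isothermal limit still
exists. It forces the scattering transform to vanish in the mean at
infinity. The degree argument of \cite{AP} in the spectral variable
can then be adapted to show that the current is carried by a plane set,
on which the conductivity can be read off.

Finally, we record Stokes' formula
\begin{equation}\label{stokes}
\int_{\p\Om}w^*\alpha=\int_\Om W^*d\alpha ,
\end{equation}
valid for any $H^1$-extension $W$ of $w$. It shows that the left side
is continuous in $w\in H^{1/2}$. Moreover, positivity is preserved under
pull-back by the maps $w\mapsto Mw+w_0$, where $M$ is a real matrix.
Hence it is enough to check \eqref{P} for the loops $(f_1,\dots,f_n)$,
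where $f_1,f_2,\dots$ is one fixed sequence which together with the
constants spans a dense subspace of $\cV$.

\section{APPLICATIONS OF THEOREM \ref{main}}\label{sec:appl}

We state two consequences; their proofs are in Section
\ref{sec:cons}. A Riemann map identifies the spaces $H^1$ and $H^1_0$
of $\Om$ with those of the unit disc $\D$. It preserves \eqref{conj},
\eqref{stokes}, the classes $\Sigma_{a,b}$ and isotropy. So from now on
$\Om=\D$. We write
\[
\T=\p\D,\qquad\D_e=\{|z|>1\},\qquad\Ann_r=\{1<|z|<r\}.
\]

\subsection{Isotropic Conductivities}

Fine mixtures of isotropic materials approximate anisotropic ones.
One therefore expects isotropy to require an asymptotic condition in
addition to the closed conditions \eqref{P}. It turns out to be a bound
on exponential type. If \eqref{P} holds, then for each $k\in\C$ there is
a unique $G_k\in\cV$ which continues holomorphically to $\D_e$ and
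satisfies $e^{-kz}G_k(z)\to1$ at infinity. It is found from a Fredholm
equation on $\T$, see Lemma \ref{cgo}.

\begin{theorem}\label{iso}
An operator $\Lambda$ as in Theorem \ref{main} is the
Dirichlet-to-Neumann map of a measurable scalar conductivity with
values in $[a,b]$ if and only if \eqref{P} holds and
\begin{equation}\label{type}
\limsup_{k\to\infty}\frac{\log\|G_k\|_{L^\infty(\T)}}{|k|}\le1 .
\end{equation}
\end{theorem}

\subsection{Reconstruction by Linear Programming}

Harrach \cite{Ha} showed that the inverse problem with finitely many
unknowns is equivalent to a convex program. The inequalities \eqref{P}
lead to linear programs for a general $\sigma\in\Sigma_{a,b}(\D)$.

Let $f_{2j-1}$ and $f_{2j}$, $j\ge1$, be the Cauchy pairs of
$\Lambda_\sigma$ which differ from $z^j$ and $iz^j$, respectively, only
in the negative Fourier modes (Lemma \ref{ext}). Let $U_j$ be the
solution $u+iv$ of \eqref{conj} with boundary values $f_j$. Given a
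bounded continuous real function $\Phi$ on $\C^m$ and $n\ge m$, put
\[
I_n(\Phi)=\inf_\alpha\int_\T(f_1,\dots,f_n)^*\alpha .
\]
The infimum is over the test forms on $\C^n$ for which
$d\alpha-\Phi\,dp_1\wedge dq_1$ is positive, with $\Phi$ evaluated at
the first $m$ coordinates. The constraints are linear inequalities for
$\alpha$ and do not involve the data. The objective is linear and uses
$n$ measurements.

\begin{theorem}\label{lp}
The map $U_1$ is quasiconformal, and $(U_1)_*\sigma=\diag(1,\rho)$ with
$a^2\le\rho\le b^2$. If $\tilde f_j=U_j\circ U_1^{-1}$, then
\[
\lim_{n\to\infty}I_n(\Phi)
=\int_{U_1(\D)}\Phi(\tilde f_1,\dots,\tilde f_m).
\]
\end{theorem}

Since $\tilde f_1$ is the identity, these limits determine all the
functions $\tilde f_j=\tilde u_j+i\tilde v_j$. The conductivity is then
found from $\p_1\tilde v_j=-\rho\,\p_2\tilde u_j$. At almost every point
some $\p_2\tilde u_j$ is non-zero, because the $\sigma$-harmonic
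extension of the identity of $\T$ has non-zero Jacobian almost
everywhere \cite{AN}.

\section{PROOF OF THEOREM \ref{main}}\label{sec:proof}

\subsection{Positive Forms}

We begin with necessity. Let $\sigma\in\Sigma_{a,b}(\D)$, and let the
components of $W=u+iv:\D\to\C^n$ solve \eqref{conj}. At a given point
put $\gamma=\sqrt{\det\sigma}$ and $M=(\sigma/\gamma)^{1/2}$. Then
$\det M=1$ and $MJM=J$, so $M\nabla v_j=\gamma JM\nabla u_j$. This says
that the two columns of $DW\,M$ have the form $\xi$, $J_\gamma\xi$.
Therefore
\begin{equation}\label{pull}
W^*\omega=\omega(\xi,J_\gamma\xi)\,dx^1\wedge dx^2\ge0
\quad\text{for every positive }\omega,
\end{equation}
and \eqref{P} follows from \eqref{stokes}.

For the converse we need to know that positivity matters only near the
loop.

\begin{lemma}\label{loc}
Let $C_1,C_2\subset\R^n$ be compact and convex. Let $\omega$ be a
bounded continuous $2$-form and $\alpha$ a smooth $1$-form such that
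$d\alpha-\omega$ is positive at the points of $C_1+iC_2$. For every
$\e>0$ there is a test form $\alpha'$, equal to $\alpha+\e\,p\cdot dq$ at
these points, such that $d\alpha'-\omega$ is positive everywhere.
\end{lemma}

\begin{proof}
For a smooth function $\Psi$ on $\R^n$ and $\xi=\xi'+i\xi''$ we have
\[
d(\nabla\Psi(p)\cdot dq)(\xi,J_\gamma\xi)
=\gamma\,\Psi''(p)\xi'\cdot\xi'+\gamma^{-1}\Psi''(p)\xi''\cdot\xi''.
\]
The form $-\nabla\Psi(q)\cdot dp$ gives the same expression with
$\Psi''(q)$. In particular $d(\alpha+\e\,p\cdot dq)-\omega$ is positive
in a bounded neighbourhood $U$ of $C_1+iC_2$.

Take a smooth $h$ on $\R$ with $h=0$ on $(-\infty,0]$, $h''>0$ on
$(0,\infty)$ and $h''=1$ on $[1,\infty)$, and put
\[
\Psi_j(p)=\int_{|e|=1}h\Big(p\cdot e-\max_{y\in C_j}y\cdot e\Big)\,de .
\]
This function is convex and its gradient vanishes on $C_j$. Its Hessian
is bounded, and is uniformly positive definite outside any
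neighbourhood of $C_j$. Let $\chi\in C_0^\infty(\C^n)$ equal $1$ on $U$.
Then
\[
\alpha'=\chi\,(\alpha+\e\,p\cdot dq)
+t\big(\nabla\Psi_1(p)\cdot dq-\nabla\Psi_2(q)\cdot dp\big)
\]
has the required properties when $t$ is large.
\end{proof}

For the rest of this section we assume \eqref{P}. Constants $C$ may
depend on $a$, $b$ and $\Lambda$.

\subsection{Conjugate Functions in the Exterior}

As noted above, $\Lambda$ is symmetric and non-negative, so
$\Lambda1=0$. Let $H_+$ and $H_-$ be the subspaces of $H^{1/2}(\T;\C)$
with Fourier modes $n\ge0$ and $n<0$, and let $P_+$ be the projection
onto $H_+$. Let $\cO$ be the real vector space of all $f\in\cV$ for which
$P_+f$ is entire. Such an $f$ continues holomorphically to $\D_e$ and
belongs to $H^1(\Ann_r)$ for every $r$. Put $\|f\|_*=\max_{|z|=2}|f|$.

\begin{lemma}\label{ext}
The map $P_+:\cV\to H_+$ has a bounded real-linear inverse $S$. If
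$f=u+iv\in\cO$, then $|u|,|v|\le\|f\|_*$ in $\Ann_2$ and a.e.\ on $\T$.
\end{lemma}

\begin{proof}
Let $\Lambda_1$ be the Fourier multiplier $|n|$. Comparing coefficients,
we get $2\Lambda_1\re P_+f=(\Lambda_1+\Lambda)u$ for $f\in\cV$. Since
$\Lambda_1+\Lambda$ is coercive modulo constants, $P_+$ is an
isomorphism from $\cV/\C$ onto $H_+/\C$. It fixes the constants, and the
first claim follows.

Let $h$ be smooth, with $h=0$ on $(-\infty,\|f\|_*]$ and $0<h'\le1$
elsewhere. By Stokes' formula and \eqref{P} for the form $h(p)\,dq$,
\[
\int_{\Ann_2}h'(u)|\nabla u|^2=-\int_\T h(u)\,dv\le0 .
\]
Hence $h(u)=0$ in $\Ann_2$. For $v$ we use the form $-h(q)\,dp$, and
then we replace $f$ by $-f$.
\end{proof}

It follows that the images of the polynomials under $S$ are dense in
$\cV$, and are dense in $\cO$ for the norm $\|\cdot\|_*$.

\subsection{A Substitute for the Interior}\label{sec:int}

Let $Z$ be the space of all real-linear maps $x:\cO\to\C$, with the
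topology of pointwise convergence. We write $f(x)=u(x)+iv(x)$ instead
of $x(f)$, and regard the points of $\D_e$ as elements of $Z$. Put
\[
Y=\Big\{x\in Z:\ u(x)\le\esssup_\T u,\ \ v(x)\le\esssup_\T v\
\text{ for all }u+iv\in\cO\Big\}.
\]
This set is compact. On $Y$ we have $|f|\le2\|f\|_*$, and a constant
$c\in\cO$ takes the value $c$.

Let $\cA$ be the algebra of real functions on $Z$ of the form
$\Phi(g_1,\dots,g_n)$, with $g_j\in\cO$ and $\Phi\in C^\infty(\C^n)$.
It is dense in $C(Y)$. By Lemma \ref{ext}, each $\phi\in\cA$ restricts to
a function in $H^1(\Ann_r)\cap L^\infty(\Ann_r)$. So it has a trace in
the algebra $H^{1/2}(\T)\cap L^\infty(\T)$.

The next proposition provides what would be the space of square
integrable $1$-forms on $\D$, if a conductivity existed. We use the
language of derivations with values in a Hilbert module,
cf.\ \cite{CS}.

\begin{proposition}\label{calc}
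There are a real Hilbert space $\cK$, a unital representation of $C(Y)$
by self-adjoint operators on $\cK$, an operator $\cJ$ on $\cK$, and a
linear map $d:\cA\to\cK$ with the following properties.

i. $\cJ$ is skew-adjoint, commutes with $C(Y)$, and satisfies
$a\|\eta\|\le\|\cJ\eta\|\le b\|\eta\|$.

ii. $d$ obeys the chain rule for smooth functions of several variables,
and $dv=\cJ du$ for all $u+iv\in\cO$.

iii. The antisymmetric form
$[\eta,\eta']=\langle\eta,\cJ^{-1}\eta'\rangle$ satisfies
\begin{equation}\label{st}
[d\phi,d\psi]=\int_\T\phi\,d\psi,\qquad\phi,\psi\in\cA .
\end{equation}

iv. Let $\cM$ be the closed span of the vectors $\phi\,d\psi$. If
$\eta\in\cM$ and $[\eta,\cM]=0$, then $\eta=0$.
\end{proposition}

\begin{proof}
By a $1$-form we mean here a function of
$(x,\gamma,\xi)\in Y\times[a,b]\times Z$ which is a finite sum of terms
$\kappa(x,\gamma)u(\xi)$ and $\kappa(x,\gamma)v(\xi)$, with $\kappa$
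continuous and $u+iv\in\cO$. An example is
$d\phi=\frac d{dt}\phi(x+t\xi)|_{t=0}$ for $\phi\in\cA$. Let $J_\gamma$
act on $Z$ by composition, and define
\[
\eta\wedge\eta'=\eta(\xi)\eta'(J_\gamma\xi)-\eta(J_\gamma\xi)\eta'(\xi),
\qquad(\cJ\eta)(\xi)=-\gamma\,\eta(J_\gamma\xi).
\]
Then $\cJ du=dv$, $\cJ^2=-\gamma^2$, and
\begin{equation}\label{sym}
\eta\wedge\cJ\eta'
=\gamma\big(\eta(\xi)\eta'(\xi)+\eta(J_\gamma\xi)\eta'(J_\gamma\xi)\big).
\end{equation}
Let $\cQ$ be the span of the pointwise products of two $1$-forms. For
$\Theta\in\cQ$ put
\begin{equation}\label{sub}
\fp(\Theta)=\inf\Big\{\sum_j\int_\T\phi_j\,d\psi_j:\
\sum_jd\phi_j\wedge d\psi_j\ge\Theta\Big\},
\end{equation}
with finite sums and $\phi_j,\psi_j\in\cA$. Such sums exist, since
$du\wedge dv=\gamma u(\xi)^2+\gamma^{-1}v(\xi)^2$.

We claim that $\fp(0)=0$. Suppose $\sum d\phi_j\wedge d\psi_j\ge0$.
Write $\phi_j=\Phi_j(w)$ and $\psi_j=\Psi_j(w)$ with one linearly
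independent list $w\in\cO^n$, and let $\alpha=\sum\Phi_j\,d\Psi_j$. We
have $w(Z)=\C^n$. By the Hahn--Banach theorem $w(Y)=C_1+iC_2$, where
$C_1$ and $C_2$ are the closed convex hulls of the essential ranges of
$\re w$ and $\im w$ on $\T$. So $d\alpha$ is positive on $C_1+iC_2$.
Lemma \ref{loc} and \eqref{P} give
$\sum\int_\T\phi_j\,d\psi_j=\int_\T w^*\alpha\ge0$, as claimed.

Hence $\fp$ is finite and sublinear. Let $T$ be any linear functional
on $\cQ$ with $T\le\fp$. Then $T$ is non-negative on non-negative
elements, and $T(d\phi\wedge d\psi)=\int_\T\phi\,d\psi$. By \eqref{sym},
$\langle\eta,\eta'\rangle=T(\eta\wedge\cJ\eta')$ is a semi-definite inner
product on the $1$-forms. Let $\cK$ be the associated Hilbert space.
Multiplication by a continuous function is bounded and symmetric. Since
$\eta\wedge\cJ^2\eta=0$ and
$\cJ\eta\wedge\cJ^2\eta=\gamma^2\,\eta\wedge\cJ\eta$, properties i--iii
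hold.

To obtain iv we divide out the null space
$\cN=\{\eta\in\cM:[\eta,\cM]=0\}$. This is an abstract version of the
passage to an effective conductivity in homogenization \cite{Mi}. We
have $\cM\perp\cJ^{-1}\cN$. Let $\Pi$ be the orthogonal projection onto
\[
\cK'=(\cN\oplus\cJ^{-1}\cN)^\perp,
\]
and put $\cJ'=\Pi\cJ|_{\cK'}$ and $d'=\Pi d$. As $\cN$ is invariant under
$C(Y)$, the projection commutes with $C(Y)$. The operator $\cJ'$ is
skew-adjoint with norm at most $b$.

If $\eta\in\cK'$, then $\eta\perp\cN$ gives $\cJ\eta\perp\cJ^{-1}\cN$. So
$\cJ\eta-\cJ'\eta\in\cN$, and applying $\Pi\cJ^{-1}$ we get
$\eta=\Pi\cJ^{-1}\cJ'\eta$. Thus $\|\cJ'\eta\|\ge a\|\eta\|$, and the
inverse of $\cJ'$ is $\Pi\cJ^{-1}|_{\cK'}$. In particular, the new
bracket is the restriction of the old one.

For $\eta\in\cM$ we have $\eta-\Pi\eta\in\cN$. So $\Pi$ preserves the
bracket on $\cM$, and the bracket is non-degenerate on the closed space
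$\Pi\cM=\cM\ominus\cN$. Finally
$\langle\nu,du\rangle=[\nu,dv]=0$ for $\nu\in\cN$. Hence $du\in\cK'$ and
$d'v=\cJ'd'u$. Thus $(\cK',\cJ',d')$ satisfies i--iv.
\end{proof}

For $f=u+iv\in\cO$ define a positive measure $m_f$ on $Y$ by
\begin{equation}\label{mf}
\int\phi\,dm_f=\langle\phi\,du,du\rangle=[\phi\,du,dv]
=T(\phi\,du\wedge dv).
\end{equation}
Its mass is $\|du\|^2=\langle\Lambda u,u\rangle$, so $df=0$ when $f$ is
constant. Let $X$ be the closure of the union of the supports of all
the $m_f$. This compact set is our substitute for $\overline\D$. By ii,
functions vanishing on $X$ annihilate $\cM$, and so
$\|\phi\eta\|\le\max_X|\phi|\,\|\eta\|$ for $\eta\in\cM$. We shall also use
that $[\phi\eta,\eta]=\langle\phi\eta,\cJ\eta\rangle=0$ for real $\phi$
and $\eta\in\cK$.

\begin{lemma}\label{basic}
Let $\phi,\phi_j\in\cA$.

i. $\|\phi\|_{H^{1/2}(\T)/\R}\le C\|d\phi\|$. In particular $X$ is not
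empty.

ii. If $0\le\phi_j\le1$ and $\|d\phi_j\|\to0$, then a subsequence
converges to one and the same constant in $L^2(\T)$ and in every
$L^2(m_f)$.

iii. $\|\phi\|_{L^\infty(\T)}\le\max_X|\phi|$.

iv. If $\phi_j\to0$ uniformly on $X$ and $\|d\phi_j\|$ is bounded, then
$d\phi_j\to0$ weakly.
\end{lemma}

\begin{proof}
For $u+iv\in\cO$, formula \eqref{st} gives
\[
\Big|\int_\T\phi\,du\Big|\le a^{-1}\|d\phi\|\,
\langle\Lambda u,u\rangle^{1/2}\le C\|d\phi\|\,\|u\|_{H^{1/2}} .
\]
These $u$ are dense in $H^{1/2}(\T)$, and i follows.

In ii we may therefore assume that $\phi_j\to c$ in $H^{1/2}(\T)$. Put
$\psi_j=(\phi_j-c)^2$. Then $\|d\psi_j\|\to0$. The traces of $\psi_ju$ are
bounded in $H^{1/2}$ and tend to zero in $L^2$, hence weakly in
$H^{1/2}$. By \eqref{st},
\[
\int\psi_j\,dm_f=\int_\T\psi_ju\,dv-[u\,d\psi_j,dv]\to0 .
\]

As a special case of ii, if $0\le\psi\le1$ and $d\psi=0$, then $\psi$
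equals the same constant on $X$ and a.e.\ on $\T$. To get iii, apply this
to $\psi=\chi(\phi)$, where the smooth function $\chi:\R\to[0,1]$
vanishes exactly on $\{|t|\le\max_X|\phi|\}$.

In iv, the traces of $\phi_j$ are bounded in $H^{1/2}$ and tend to zero
uniformly, by i and iii. So for $\kappa,\psi\in\cA$,
\[
[d\phi_j,\kappa\,d\psi]=\int_\T\kappa\phi_j\,d\psi
-[\phi_j\,d\kappa,d\psi]\to0 .
\]
Every weak limit point of $d\phi_j$ is then zero by Proposition
\ref{calc}.iv.
\end{proof}

We extend $d$ and $\cJ$ complex-linearly. Call $g\in\cA+i\cA$
{\em analytic} if $dg=h\,df$ for some $f\in\cO$ and $h\in C(Y;\C)$, and if
$g|_{\Ann_2}$ continues to a non-constant holomorphic function on
$\D_e$, again denoted by $g$. Non-constant elements of $\cO$ are
analytic, and so are non-constant polynomials in one of them. The next
lemma is an argument principle on $X$.

\begin{lemma}\label{arg}
Let $g$ be analytic and $r>1$. Let $n_g(y)$ be the winding number of
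$g|_{|z|=r}$ around $y\in\C$, minus the number of solutions of $g=y$ in
$\Ann_r$.

i. Up to null sets, $n_g$ is non-negative and independent of $r$. For
smooth real $\chi$,
\begin{equation}\label{deg}
\int\chi(g)|h|^2dm_f=\int_\C\chi\,n_g,\qquad
\|d\chi(g)\|^2\le C\int_\C|\nabla\chi|^2n_g .
\end{equation}

ii. If $n_g=0$ a.e.\ near $y$, then $y\notin g(X)$.

iii. If $g=z+O(1/z)$ at infinity, then $g$ is univalent in $\D_e$ and
$n_g$ is a.e.\ the characteristic function of $\C\setminus g(\D_e)$. This
set contains $g(X)$ and lies in $\{|y|\le2\}$.
\end{lemma}

\begin{proof}
Choose $\Xi$ with $\p_1\Xi=\chi$. By the chain rule, \eqref{st}, and
Stokes' formula in $\Ann_r$,
\begin{align*}
\int\chi(g)|h|^2dm_f&=[d\,\Xi(g),d\im g]=\int_\T\Xi(g)\,d\im g\\
&=\int_{|z|=r}\Xi(g)\,d\im g-\int_{\Ann_r}\chi(g)|g'|^2
=\int_\C\chi\,n_g .
\end{align*}
Also $d\chi(g)=\kappa_1du+\kappa_2\cJ du$, where
$\kappa_1^2+\kappa_2^2=|\nabla\chi(g)|^2|h|^2$. This proves i.

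For ii take $\chi:\C\to[0,1]$ supported near $y$ and equal to $1$ only
at $y$. Then $d\chi(g)=0$. If $y\in g(X)$, Lemma \ref{basic}.ii gives
$g=y$ a.e.\ on $\T$, which is impossible as $g$ is not constant.

In iii the winding number is $1$ for large $r$. So almost every value
is taken at most once in $\D_e$, and the open mapping theorem gives
univalence. That the omitted set of such a function lies in
$\{|y|\le2\}$ is classical \cite[Ch.\ 1]{Po}.
\end{proof}

\subsection{Exponentially Growing Solutions}

We now solve the exterior problem of \cite{ALP} for the operator
$\Lambda$. We write $e^{kz}$ where \cite{AP,ALP} have $e^{ikz}$.

\begin{lemma}\label{cgo}
i. For $k,c\in\C$ there is a unique $G_{k,c}\in\cO$ such that
$e^{-kz}G_{k,c}(z)\to c$ as $z\to\infty$. It is real-linear in $c$ and
smooth in $k$, and its $k$-derivatives belong to $\cO$.

ii. Let $|c|=1$. Then $G_{k,c}$ has no zeros on $X\cup\D_e$. For $k\ne0$
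put
\[
\varphi_{k,c}=k^{-1}\log(G_{k,c}/c),
\]
where the logarithm is continuous in $k$ and vanishes at $k=0$. This
function is represented by an analytic element, and
\begin{equation}\label{phi}
\varphi_{k,c}=z+O(1/z),\qquad|\varphi_{k,c}|\le2\ \text{ on }X,\qquad
\|d\varphi_{k,c}\|\le C .
\end{equation}
\end{lemma}

\begin{proof}
If $0\ne f\in\cO$ and $e^{-kz}f\to0$, then on large circles $f$ has
negative winding number around the points near $0$. This contradicts
Lemma \ref{arg}.i, and uniqueness follows.

Write $G_{k,c}=Sh$. The condition $P_+(e^{-kz}G_{k,c})=c$ becomes
\[
h+K_kh=ce^{kz},\qquad K_kh=e^{kz}P_+\big(e^{-kz}(Sh-h)\big).
\]
As $Sh-h\in H_-$, the last projection is given by a Cauchy integral over
$|z|=r$, for any $r>1$. Thus $K_k$ maps $H_+$ continuously into the
entire functions and depends smoothly on $k$. So $K_k$ is compact on
$H_+$, and every solution $h$ is entire. By uniqueness $I+K_k$ is
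injective, hence invertible. This proves i. The difference quotients in
$k$ converge locally uniformly in $\D_e$, and so uniformly on
$Y\cup\Ann_2$.

We have $G_{0,c}=c$. For $k\ne0$ and large $r$, the winding number of
$G_{k,c}|_{|z|=r}$ is zero around all points near $0$. By Lemma
\ref{arg}, $G_{k,c}$ omits a neighbourhood of $0$ on $X\cup\Ann_r$. For a
fine partition $0=t_0<\dots<t_N=1$, the quotients
$G_{t_{j+1}k,c}/G_{t_jk,c}$ are therefore uniformly close to $1$ on
$X\cup\Ann_2$. The sum of their principal logarithms equals
$k\varphi_{k,c}$ there. After a smooth cut-off it is an element of
$\cA+i\cA$, and its differential is $G_{k,c}^{-1}dG_{k,c}$. So
$\varphi_{k,c}$ is analytic. By continuity in $k$, the function
$k\varphi_{k,c}-kz$ vanishes at infinity. The rest of \eqref{phi} follows
from Lemma \ref{arg}.
\end{proof}

For a genuine conductivity, $\varphi_{k,1}$ tends to the isothermal
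coordinate as $k\to\infty$ \cite{ALP}. The main point of our proof is
that the limit exists under \eqref{P} alone.

\begin{lemma}\label{limit}
The traces of $\varphi_{k,1}$ converge weakly in $H^{1/2}(\T)$ as
$k\to\infty$ in $\C$.
\end{lemma}

\begin{proof}
The traces are bounded by \eqref{phi} and Lemma \ref{basic}. Consider a
sequence $k\to\infty$ along which $k/|k|\to e_0$,
$\varphi_{k,1}\to\zeta$ weakly in $H^{1/2}(\T)$, and
$d\varphi_{k,1}\to\eta$ weakly in $\cK+i\cK$. Put $\cI=\cJ|\cJ|^{-1}$, so
that $\cI^2=-1$. We claim that
\begin{equation}\label{hol}
\cI\eta=-i\eta .
\end{equation}

Write $k\varphi_{k,1}=\ell+i\vartheta$. The relation $dv=\cJ du$ for
$u+iv=G_{k,1}=e^{\ell+i\vartheta}$ reads
\[
(\cJ\cos\vartheta-\sin\vartheta)\,d\ell
=(\cos\vartheta+\cJ\sin\vartheta)\,d\vartheta .
\]
The spectrum of $\cJ$ consists of points $it$ with $a\le|t|\le b$. So
$\cJ\cos s-\sin s$ is invertible for real $s$. Its inverse and the
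function
\[
Q(s)=(\cJ\cos s-\sin s)^{-1}(\cos s+\cJ\sin s)=\sum_{m}Q_me^{ims}
\]
are smooth and periodic, so their Fourier series converge absolutely in
norm. The coefficients are functions of $\cJ$. We may therefore
substitute the commuting unitary operator $e^{i\vartheta}$ for $e^{is}$,
and we obtain
\[
\frac{d\ell}{|k|}=Q_0\frac{d\vartheta}{|k|}
+\sum_{m\ne0}Q_m\,d\Big(\frac{e^{im\vartheta}}{im|k|}\Big).
\]
The differentials in the sum are bounded uniformly in $m$ and $k$. Each
of them tends weakly to zero by Lemma \ref{basic}.iv. Hence so does the
sum.

To compute $Q_0$, replace $\cJ$ by $it$. Then
$Q(s)=-\frac d{ds}\log(t\cos s+i\sin s)$, which has mean value
$-i\operatorname{sign}t$. Thus $Q_0=-\cI$. In the limit we get
$\re(e_0\eta)=-\cI\im(e_0\eta)$, which is \eqref{hol}.

Now let $(\zeta',\eta')$ be the limit along another such sequence. Put
$g=\zeta-\zeta'$ and $\beta=\re(\eta-\eta')$. By \eqref{hol},
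$\im(\eta-\eta')=\cI\beta$. The identity \eqref{st} extends to the norm
closure of the linear space of pairs $(\phi|_\T,d\phi)$, and this closure
contains all weak limits. So, with $\hat g(n)$ the Fourier coefficients,
\[
\pi\sum_nn|\hat g(n)|^2=\int_\T\re g\;d\im g=[\beta,\cI\beta]
=\langle\beta,|\cJ|^{-1}\beta\rangle\ge0 .
\]
But $g\in H_-$ by \eqref{phi}. Hence $g=0$.
\end{proof}

For $x\in X\cup\D_e$ write
\[
G_{k,c}(x)=cA(x,k)+\bar cB(x,k).
\]
Then $A(x,0)=1$ and $B(x,0)=0$. Since $G_{k,c}(x)\ne0$ for all $|c|=1$,
continuity in $k$ gives $|B|<|A|$ everywhere. We define $s(k)$ and the
scattering transform $\tau(k)$ by the expansions
\[
A=e^{kz}\Big(1+\frac{s(k)}z+\cdots\Big),\qquad
B=e^{kz}\Big(\frac{\overline{\tau(k)}}z+\cdots\Big),\qquad z\in\D_e .
\]
The first two assertions of the next lemma are proved as in \cite{AP}.
The identity used for the third is familiar from the Plancherel formula
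of \cite{BC}.

\begin{lemma}\label{dbar}
On $X\cup\D_e$ we have $\p_{\bar k}A=\tau B$ and $\p_kB=\bar\tau A$.
Moreover $|\tau|\le1$, and
\begin{equation}\label{mean}
\int_{|k|<R}|\tau|^2=o(R^2)\quad\text{as }R\to\infty .
\end{equation}
\end{lemma}

\begin{proof}
Let $k=k_1+ik_2$. The element
$\frac12(\p_{k_1}G_{k,c}+\p_{k_2}G_{k,ic})$ of $\cO$ has the values
$c\,\p_{\bar k}A+\bar c\,\p_kB$. After multiplication by $e^{-kz}$ it
tends to $\overline{c\tau}$ at infinity. By uniqueness it equals
$\overline{c\tau}A+c\tau B$, which gives the two equations. The Schwarz
lemma, applied to $B/A$ in $\D_e\cup\{\infty\}$, gives $|\tau|\le1$.

The coefficients of $1/z$ in the first equation give
$\p_{\bar k}s=|\tau|^2$. The coefficient of $1/z$ in $\varphi_{k,1}$ is
$(s+\bar\tau)/k$, and by Lemma \ref{limit} it has a limit $s_0$. So
$s(k)=s_0k+o(|k|)$, and
\[
\int_{|k|<R}|\tau|^2=\frac1{2i}\int_{|k|=R}s(k)\,dk=o(R^2).\qedhere
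\]
\end{proof}

\subsection{Separation of Points}

Here we show that $X$ is a plane set. For $x\in X$ and $|\lambda|=1$,
the function $V=\lambda A+\bar\lambda\bar B$ of $k$ has no zeros and
satisfies $\p_{\bar k}V=\tau\bar V$. Put
\[
\delta_\lambda(x,k)=\log(V/\lambda)
=\log A+\Log(1+\bar\lambda^2\bar B/A),
\]
where $\log A(x,0)=0$ and $\Log$ is the principal branch. Then
\begin{equation}\label{delta}
\p_{\bar k}\delta_\lambda=\tau\bar\lambda^2e^{-2i\im\delta_\lambda}.
\end{equation}
On the other hand $k\varphi_{k,c}=\log A+\Log(1+\bar c^2B/A)$. So for
fixed $x$ and $k\ne0$,
\begin{equation}\label{same}
\{\delta_\lambda(x,k):|\lambda|=1\}=\{k\varphi_{k,c}(x):|c|=1\}.
\end{equation}

\begin{lemma}\label{lin}
There is a function $\e(R)\to0$, $R\to\infty$, such that
\[
|\delta_\lambda(x,k)/k-\varphi_{R,1}(x)|\le\e(R)
\quad\text{for }x\in X,\ |\lambda|=1,\ |k|=R .
\]
\end{lemma}

\begin{proof}
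Take any sequences $R_j\to\infty$, $x_j\in X$ and $\lambda_j$. The
functions $k\mapsto\delta_{\lambda_j}(x_j,R_jk)/R_j$ are bounded by
$2|k|$, by \eqref{same} and \eqref{phi}. By \eqref{delta} and Lemma
\ref{dbar}, their $\p_{\bar k}$-derivatives are bounded by $1$ and tend
to zero in $L^2_{loc}$. Hence a subsequence converges locally uniformly
to an entire function, which must be of the form $yk$.

For a second sequence $\lambda_j'$ we get in the same way a limit $y'k$.
Since $|\im(\delta_\lambda-\delta_{\lambda'})|<\pi$, we have $y'=y$. By
\eqref{same} we can choose $\lambda'_j$ with
$\delta_{\lambda'_j}(x_j,R_j)=R_j\varphi_{R_j,1}(x_j)$. So
$\varphi_{R_j,1}(x_j)\to y$ along the subsequence, and the lemma
follows.
\end{proof}

Put $A'(x)=\p_kA(x,0)$ and $B'(x)=\p_{\bar k}B(x,0)$. These functions
are continuous on $X$.

\begin{lemma}\label{sep}
The function $A'$ is injective on $X$, and
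\begin{equation}\label{lip}
|B'(x)-B'(x')|\le|A'(x)-A'(x')|,\qquad x,x'\in X .
\end{equation}
\end{lemma}

\begin{proof}
Fix $x'\in X$ and put $g_R=\varphi_{R,1}-\varphi_{R,1}(x')$. Call
$x\in X$ {\em good} if $|g_R(x)|>2\e(R)$ for some $R\ge1$.

We first show that good points are dense. Otherwise
$|g_R|\le2\e(R)$ for all $R\ge1$ on a non-empty open set $U\subset X$.
Points of the plane have zero capacity. So for large $R$ there are
smooth $\chi_R:\C\to[0,1]$, equal to $1$ for $|y|\le2\e(R)$ and to $0$ for
$|y|\ge\frac12$, with $\|\nabla\chi_R\|_{L^2}\to0$. By Lemma \ref{arg},
$\|d\chi_R(g_R)\|\to0$. Now $\chi_R(g_R)=1$ on $U$, and $m_f(U)>0$ for some
$f$. By Lemma \ref{basic}.ii, $\chi_R(g_R)\to1$ in $L^2(\T)$ along a
sequence. Thus $|g_R|\le\frac12$ on $\T$ outside a set whose measure tends
to zero. Also $|g_R|\le4$ on $\T$ by Lemma \ref{basic}.iii. This is
impossible, since $\hat g_R(1)=1$.

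For $x\in X$ let
$D_\lambda(k)=\delta_\lambda(x,k)-\delta_\lambda(x',k)$. As $\tau(0)=0$,
\begin{equation}\label{taylor}
D_\lambda(k)=\Big(A'(x)-A'(x')
+\bar\lambda^2\,\overline{B'(x)-B'(x')}\Big)k+O(|k|^2).
\end{equation}
By \eqref{delta}, $|\p_{\bar k}D_\lambda|\le2|D_\lambda|$. The similarity
principle \cite[Ch.\ III]{Ve} states that on each disc such a function
is a holomorphic function times the exponential of a continuous one.
So either $D_\lambda\equiv0$, or its zeros are isolated, have positive
orders, and are counted by the winding number.

Let $x$ be good. By Lemma \ref{lin}, the values of $D_\lambda(k)/k$ for
$|k|=R$ and $|\lambda|=1$ lie in one disc that does not contain $0$. So
the only zero of $D_\lambda$ in $|k|\le R$ is a simple one at the
origin. Hence $D_\lambda(k)/k$ is continuous and non-zero on
$\{|\lambda|=1\}\times\{|k|\le R\}$. Its winding number in $\lambda$ is
zero at $k=R$, and therefore also at $k=0$. By \eqref{taylor} this gives
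\eqref{lip} for good $x$, and by density for all $x$.

Suppose finally that $A'(x)=A'(x')$. Then $D_\lambda=O(|k|^2)$ by
\eqref{lip} and \eqref{taylor}. If $D_\lambda\not\equiv0$, it winds at
least twice around $0$ on some circle $|k|=r<1$. This persists when $x$
is replaced by a nearby good point, contrary to the last paragraph. So
$D_\lambda\equiv0$ for all $\lambda$, which means that
$G_{k,c}(x)=G_{k,c}(x')$ for all $k$ and $c$. The derivative
$\p_{k_1}^mG_{k,c}|_{k=0}$ is the image under $S$ of a polynomial with
leading term $cz^m$. These elements span a dense subspace of $\cO$ for
$\|\cdot\|_*$, so $x=x'$.
\end{proof}

Let $f_1=u_1+iv_1=Sz$. Then $f_1=\p_{k_1}G_{k,1}|_{k=0}=A'+B'$ on $X$.

\begin{lemma}\label{ae}
For almost every $y\in\C$ there is at most one $x\in X$ with $f_1(x)=y$.
\end{lemma}

\begin{proof}
By \eqref{lip} and Kirszbraun's theorem, $B'=\Gamma\circ A'$ for a
$1$-Lipschitz map $\Gamma:\C\to\C$. Suppose that $x\ne x'$ and
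$f_1(x)=f_1(x')=y$. Then $t+\Gamma(t)=y$ at the two distinct points
$t=A'(x)$ and $t=A'(x')$. Thus $\Gamma$ preserves their distance, so it
is affine on the segment joining them, and $t+\Gamma(t)=y$ on the whole
segment. By the area formula, a Lipschitz map of the plane takes almost
every value only finitely often in a bounded set.
\end{proof}

\subsection{Construction of the Conductivity}\label{sec:end}

By Lemma \ref{arg}, $f_1$ is univalent in $\D_e$ and carries the measure
$m_{f_1}$ to Lebesgue measure on the compact set
$E=\C\setminus f_1(\D_e)$.

\begin{lemma}\label{qc}
The map $f_1|_{\D_e}$ extends to a quasiconformal homeomorphism $F$ of
$\C$.
\end{lemma}

\begin{proof}
Let $g=\sum c_nz^n$ be a non-constant polynomial in $f_1$. By Lemma
\ref{basic}.i, \eqref{deg} and \eqref{st},
\[
\sum_n|n||c_n|^2\le C\|dg\|^2\le C'[d\re g,d\im g]
=C'\pi\sum_nn|c_n|^2 .
\]
So there is $\kappa<1$, independent of the polynomial, with
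\[
\sum_{n>0}n|c_{-n}|^2\le\kappa^2\sum_{n>0}n|c_n|^2 .
\]
Expanding in Faber polynomials, we see that the Grunsky operator of
$f_1$ has norm at most $\kappa$. A univalent function whose Grunsky
operator has norm less than $1$ has a quasiconformal extension to the
plane \cite[\S9.4]{Po}.
\end{proof}

For $\phi\in\cA$ define a Borel function $\tilde\phi$ almost everywhere in
$\C$ as follows. Outside $E$ it is $\phi\circ F^{-1}$. At $y\in f_1(X)$ it
is the maximum of $\phi$ on $\{x\in X:f_1(x)=y\}$. By Lemma \ref{ae},
\begin{equation}\label{fac}
\phi=\tilde\phi\circ f_1\quad m_{f_1}\text{-almost everywhere}.
\end{equation}
Put $e_1=du_1$ and $e_2=dv_1=\cJ e_1$. By Proposition \ref{calc}.i there
is a function $\rho$ on $E$, with $a^2\le\rho\le b^2$, such that for
continuous real $\psi$
\begin{equation}\label{rho}
\langle\psi(f_1)e_1,e_1\rangle=\int_E\psi,\qquad
\langle\psi(f_1)e_2,e_2\rangle=\int_E\psi\rho .
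\end{equation}

\begin{lemma}\label{eqn}
If $u+iv\in\cO$, then $\tilde u,\tilde v\in H^1_{loc}(\C)$ and
\[
\nabla\tilde v=J\diag(1,\rho)\nabla\tilde u\quad\text{a.e.\ on }E .
\]
\end{lemma}

\begin{proof}
Let $\phi\in\cA$, $\psi\in C_0^\infty(\C)$ and $\Psi=\psi(f_1)$. By
\eqref{st} and Stokes' formula in $\D_e$,
\[
[d(\phi\Psi),dv_1]+\int_{\D_e}d(\phi\Psi)\wedge dv_1=0 .
\]
Expanding the products and using \eqref{fac}, we get
\[
\int_\C\tilde\phi\,\p_1\psi
=-[d\phi,\Psi e_2]-\int_{\D_e}\Psi\,d\phi\wedge dv_1 .
\]
For $\psi$ supported in a fixed disc, the right side is at most a
constant times $\|\psi\|_{L^2}$. The same argument with $u_1$ in place of
$v_1$ handles $\p_2\psi$. So $\tilde\phi\in H^1_{loc}(\C)$.

Choose smooth $\tilde\phi_j\to\tilde\phi$ in $H^1_{loc}(\C)$, and put
$r_j=\phi-\tilde\phi_j(f_1)\in\cA$. Then $\|dr_j\|$ is bounded by
\eqref{deg}, and $r_j\to0$ in $L^2(m_{f_1})$ by \eqref{fac}. We use a
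truncation from the theory of Dirichlet forms, cf.\ \cite{BH}. Choose
$\e_j\to0$ so slowly that $r_j/\e_j\to0$ in $L^2(m_{f_1})$. Lemma
\ref{basic}.iv, applied to $\e_j\sin(r_j/\e_j)$, shows that
$\cos(r_j/\e_j)\,dr_j\to0$ weakly. For $\eta=\Psi\cJ^le_1$, $l=0,1,2$, we
have $\cos(r_j/\e_j)\eta\to\eta$ in norm, because $\cJ$ commutes with
functions. Hence $\langle dr_j,\eta\rangle\to0$.

Now
$d\tilde\phi_j(f_1)=\p_1\tilde\phi_j(f_1)e_1+\p_2\tilde\phi_j(f_1)e_2$.
Using \eqref{rho} and the skew-adjointness of $\cJ$, we obtain in the
limit
\begin{gather*}
\langle d\phi,\Psi e_1\rangle=\int_E\psi\,\p_1\tilde\phi,\qquad
\langle d\phi,\Psi e_2\rangle=\int_E\psi\rho\,\p_2\tilde\phi,\\
\langle d\phi,\Psi\cJ e_2\rangle=-\int_E\psi\rho\,\p_1\tilde\phi .
\end{gather*}
Pairing $dv=\cJ du$ with $\Psi e_1$ gives
$\p_1\tilde v=-\rho\,\p_2\tilde u$ on $E$. Pairing it with $\Psi e_2$ gives
$\p_2\tilde v=\p_1\tilde u$.
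\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Necessity was shown in \eqref{pull}. Assume \eqref{P}, and let $F$ be
the map of Lemma \ref{qc}. Then $F(\overline\D)=E$. Define
\[
\sigma=(F^{-1})_*\diag(1,\rho)\quad\text{in }\D .
\]
As $F$ is quasiconformal and $\det\sigma=\rho\circ F$, we have
$\sigma\in\Sigma_{a,b}(\D)$.

Let $f=u+iv\in\cO$. The function $(\tilde u+i\tilde v)\circ F$ lies in
$H^1_{loc}(\C)$ and equals $f$ in $\D_e$, so its trace on $\T$ is $f$. By
Lemma \ref{eqn} it satisfies $\nabla v=J\sigma\nabla u$ in $\D$. Hence
$\Lambda_\sigma u=\p_sv=\Lambda u$. These $u$ are dense in $H^{1/2}(\T)$,
and so $\Lambda=\Lambda_\sigma$.
\end{proof}

\section{PROOFS OF THE APPLICATIONS}\label{sec:cons}

\begin{proof}[Proof of Theorem \ref{iso}]
By Theorem \ref{main} we may assume that $\Lambda=\Lambda_\sigma$ with
$\sigma\in\Sigma_{a,b}(\D)$. Extend $\sigma$ by the identity matrix. We use
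two facts from \cite[Section 3]{ALP}. First, there is a unique
quasiconformal map $F_\sigma=z+O(1/z)$, conformal in $\D_e$, such that
$(F_\sigma)_*\sigma$ is the scalar $\sqrt{\det\sigma}\circ F_\sigma^{-1}$.
Second, $G_k=G_{k,1}$ satisfies
\[
G_k=\exp\big(k(F_\sigma+o(1))\big)\quad\text{as }k\to\infty,
\]
uniformly on $\T$. So the left side of \eqref{type} equals
$\max_\T|F_\sigma|$.

If $\sigma$ is scalar, then $F_\sigma(z)=z$ and \eqref{type} holds.
Conversely, let $|F_\sigma|\le1$ on $\T$. The first Fourier coefficient of
$F_\sigma$ is $1$, so Parseval's formula gives $F_\sigma(z)=z$ on $\T$. Then
$(F_\sigma)_*\sigma$ is a scalar conductivity in $\D$, with values in
$[a,b]$, whose Dirichlet-to-Neumann map is $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lp}]
Let $\Theta=\Phi(f_1,\dots,f_m)\,du_1\wedge dv_1\in\cQ$. By the
Hahn--Banach theorem, the functional $T\le\fp$ of Section \ref{sec:int}
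can be chosen with $T(\Theta)=\fp(\Theta)$. Section \ref{sec:end} then
produces $F$, $\rho$, functions $\tilde f_j$, and a conductivity $\sigma'$
with $\Lambda_{\sigma'}=\Lambda_\sigma$. By the uniqueness theorem of
\cite{ALP}, $\sigma'=H_*\sigma$ for a quasiconformal $H:\D\to\D$ fixing the
boundary. Hence $U_j=\tilde f_j\circ F\circ H$, and in particular
$U_1=F\circ H$. This proves the first assertion, and shows that the
$\tilde f_j$ are the functions in the statement. By \eqref{mf} and
\eqref{fac},
\[
\fp(\Theta)=\int\Phi(f_1,\dots,f_m)\,dm_{f_1}
=\int_E\Phi(\tilde f_1,\dots,\tilde f_m).
\]

It remains to show that the non-increasing sequence $I_n(\Phi)$ tends to
this number. Put $\omega=\Phi\,dp_1\wedge dq_1$ and $W=(U_1,\dots,U_n)$. By
\eqref{stokes} and \eqref{pull},
$I_n(\Phi)\ge\int_\D W^*\omega=\fp(\Theta)$.

For the other direction, let $\e>0$ and take a nearly optimal sum in
\eqref{sub}. Express it through a linearly independent list
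$w\in\cO^N$ that begins with $f_1,\dots,f_m$. Lemma \ref{loc} gives a test
form $\alpha$ on $\C^N$ such that $d\alpha-\omega$ is positive and
$\int_\T w^*\alpha<\fp(\Theta)+\e$. This inequality survives if we replace
the last $N-m$ entries of $w$ by close approximations in $H^{1/2}$. We
choose each of them to be a constant plus a real linear combination of
$f_1,\dots,f_n$, with $n$ large. The pull-back of $\alpha$ by the
corresponding affine map $\C^n\to\C^N$ is admissible for $I_n(\Phi)$. So
$I_n(\Phi)<\fp(\Theta)+\e$.
\end{proof}

\end{document}
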